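\documentclass[12pt]{amsart}
\usepackage{latexsym, amssymb}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\CS{\mathcal S}
\newcommand\CalD{\mathcal D}
\newcommand\CH{\mathcal H}
\newcommand\CU{\mathcal U}
\newcommand\CT{\mathcal T}
\newcommand\CW{\mathcal W}
\newcommand\CI{\mathcal I}
\newcommand\CP{\mathcal P}
\newcommand\CQ{\mathcal Q}
\newcommand\FS{\mathfrak S}
\newcommand\BZ{\mathbf Z}
\newcommand\la{\lambda}
\newcommand\La{\varLambda}
\newcommand\z{\zeta}
\newcommand\w{\omega}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\iv{^{-1}}
\newcommand\hW{\widehat W}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Perf{\operatorname{Perf}}
\newcommand\gr{\operatorname{gr}}
\newcommand\pr{\operatorname{pr}}
\newcommand\tr{\operatorname{tr}}
\newcommand\ch{\operatorname{ch}}
\newtheorem{thm}{Theorem}[section]
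\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\def\para#1{\par\medskip\textbf{#1} \addtocounter{thm}{1}}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}
\title[Unipotent representations]{Unipotent representations associated to \\ complex reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Malle attached to the complex reflection group $G(e,e,n)$ a set of
``unipotent characters'', defined by the combinatorics of symbols. We
construct the category of representations behind them. We define a monoidal
category for $G(e,p,n)$ from affine Soergel bimodules at a root of unity,
and prove that the categorical trace of Frobenius on it is semisimple. Its
simple objects, including the cuspidal ones, are parametrized by Malle's
symbols. We determine the Harish-Chandra series and the eigenvalues of
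Frobenius, and show that the Deligne--Lusztig objects of all braids
decompose according to Malle's Fourier transform.
\end{abstract}
\maketitle

\addtocounter{section}{-1}
\section{Introduction}

The Green functions associated to $G(e,p,n)$ by Shoji [S] imitate those of
the finite orthogonal groups. They are part of the evidence that certain
complex reflection groups are the Weyl groups of unknown objects, called
spetses by Brou\'e, Malle and Michel [BMM]. For $G(e,e,n)$, Malle [M]
defined unipotent characters, together with their Harish-Chandra series,
eigenvalues of Frobenius and Fourier matrices. These are numerical data
given by formulas. The basic problem of the subject is to find
representations which give rise to them.

The unipotent representations of a finite reductive group can be recovered
from its Hecke category, as the categorical centre or trace of Frobenius
([L], [Et], [Re]). This makes sense without the group. In this paper we
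construct a Hecke category for $G(e,p,n)$, for all $e \ge 2$ and all $n$
(Theorem 2.2), and compute its trace of Frobenius for every $q$ which is not
a root of unity. Symbols play no part in the definition. Nevertheless the
trace is a semisimple category, and its simple objects are parametrized by
all the symbols of rank $n$ (Theorems 4.2 and 4.5). For $p = e$ they are
exactly Malle's unipotent characters, in the split case and in the twisted
cases. Each braid defines an object of the trace, which replaces the
cohomology of a Deligne--Lusztig variety. Its decomposition is governed by
the characters of the Hecke algebra and the Fourier transform (Theorem 5.3).
In this sense the spets $G(e,e,n)$ exists.

Previous categorical results for non-real groups treat small ranks or one
family at a time. Fourier matrices were realized by means of quantum groups
by Bonnaf\'e--Rouquier [BR] and Lacabanne [La] for $G(e,1,n)$, and by
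Lacabanne--Tubbenhauer--Vaz [LTV] for one family of $G(e,e,n)$. The
realization of the affine Weyl group which we use is due to Elias [E], who
pointed out its relation to $G(e,e,n)$; see also [EJY]. A Hecke category for
one cell, based on this realization, is proposed in [LTV].

Our main tool is a central object of the affine Hecke category which appears
at roots of unity. It is a Frobenius twisted analogue of Gaitsgory's central
sheaf of the vector representation (cf.\ [AB]). We pass to a finite Hecke
category by adjoining a section of this object and imposing a stability
condition. This step is modelled on the work of
Gorsky--Negu\c t--Rasmussen [GNR] and Oblomkov--Rozansky [OR] in type $A$.
The trace is then computed from the spectrum of Jucys--Murphy operators, in
the spirit of [DVV] and [BSW].

Our group $G(e,1,n)$ plays the role of the disconnected group $O_{2n}$, as
in [S]. We do not treat the spets which generalizes $Sp_{2n}$, nor the
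primitive groups.

\par\bigskip
\begin{center}{\sc Table of contents}\end{center}
\par\medskip
0. \ Introduction \par
1. \ The affine Hecke category at a root of unity \par
2. \ The Hecke category associated to $G(e,p,n)$ \par
3. \ The trace of Frobenius \par
4. \ Unipotent representations associated to $G(e,p,n)$ \par
5. \ The Fourier transform \par
6. \ Examples

\section{The affine Hecke category at a root of unity}

\para{1.1.}
Fix $e \ge 2$ and a primitive $e$-th root of unity $\z$. Triangulated
categories are understood as idempotent complete stable $\infty$-categories
over $\CC$. We write $\Hom$ for the complex of morphisms and $\Hom^i$ for
its cohomology. Subcategories are generated as thick subcategories, and
tensor products are written by juxtaposition. In sections 1 and 2 there is
an internal grading with shift $(1)$, and $\Hom$ includes all internal
degrees. The indeterminate $t$ acts on Grothendieck groups by $(-1)$.

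Let $R = \CC[x_1, \dots, x_n]$ with $\deg x_i = 1$. By a {\it basis} of a
category we mean a generating semiorthogonal family $(M_w)$ with
$\Hom(M_w,M_w) = R$. The quotient by the other members of a basis defines a
multiplicity functor $\gr_w$ with values in $\Perf(R)$.

Let $\hW = \ZZ^n \rtimes \FS_n$ be the group of bijections $w$ of $\ZZ$ such
that $w(i+n) = w(i)+n$. It is generated by the simple reflections $s_i$ and
by $\w : i \mapsto i+1$. The translation $z^\la$ maps $i$ to $i + n\la_i$
for $1 \le i \le n$. We call $|\la| = \sum\la_i$ the winding number of
$z^\la u$, for $u \in \FS_n$. Put $x_{i+n} = \z x_i$ and $w(x_i) = x_{w(i)}$.
Then $\hW$ acts on $R$ through $G(e,1,n)$.

\para{1.2.}
We use the Soergel bimodules of Abe [A]. A {\it lattice} is a graded
$R$-bimodule $M$, free of finite rank on either side, together with a
decomposition of $M \otimes_R \operatorname{Frac}R$ indexed by $\hW$, such
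that $mf = w(f)m$ on the $w$-component. Morphisms respect the decomposition.
Let $R_w$ be the lattice of rank one with label $w$. For $I \subset \hW$,
let $M^I$ be the image of $M$ in the components indexed by $I$.

Let $\CS$ be the additive monoidal category generated by
$B_s = R\otimes_{R^s}R$ and $R_\w^{\pm 1}$, closed under shifts and direct
summands. Put $\CalD = \CalD_n = K^b(\CS)$. The finite dihedral parabolic
subgroups act as usual, so the results of [A] apply. Thus $K_0(\CalD)$ is the
affine Hecke algebra, and
\par\medskip\noindent
(1.2.1) \ for $B \in \CS$, the module $B^w$ is graded free, and its graded
rank is given by the coefficient of $w$ in the class of $B$.
\par\medskip
The Rouquier complexes $\Delta_s = [B_s(1) \to R(1)]$ and
$\nabla_s = [R(-1) \to B_s]$, with $B_s$ in degree 0, are mutually inverse
and satisfy the braid relations. Write $T_i = \Delta_{s_i}$ and $\w = R_\w$.
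Products of these and their inverses are called braids. Reduced expressions
define $\Delta_w$ and $\nabla_w$, and we have Rouquier's formula (cf.\ [LW])
\begin{equation*}
\tag{1.2.2}
\Hom(\Delta_v, \nabla_w) = \delta_{v,w}R.
\end{equation*}
The usual proof works here. If $us < u$, then
$(BB_s)^u \simeq (BB_s)^{us} \simeq B^{\{u,us\}}$, and by (1.2.1) the kernel
of $B^{\{u,us\}} \to B^{us}$ is $u(\alpha_s)B^u$. By induction
$(\Delta_w)^u$ is acyclic for $u \ne w$. Hence $\Hom(\Delta_w, 1) = 0$ for
$w \ne 1$, and (1.2.2) follows.

For a linear form $\alpha$, we write $M/\alpha$ for the cone of
$\alpha : M(-1) \to M$. There is a triangle
\begin{equation*}
\tag{1.2.3}
T_i(-1) \to T_i\iv \to R/\alpha_i, \qquad \alpha_i = x_i - x_{i+1}.
\end{equation*}

\para{1.3.}
Put $Y_1 = \w T_{n-1}\iv\cdots T_1\iv$ and $Y_{i+1} = T_iY_iT_i$. These
braids commute, and $\pi = Y_1\cdots Y_n$ is equal to $\w^n$. For
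$w = z^\la u$ put $J_w = Y^\la T_u$, where $T_u = \Delta_u$. We say that
$\mu \in \ZZ^n$ is deep if $\mu_1 \gg \dots \gg \mu_n$. For such $\mu$ we
have $Y^\mu J_w = \nabla_{z^\mu w}$. Hence the $J_w$ form a basis of $\CalD$,
and
\begin{equation*}
\tag{1.3.1}
\Hom(Y^\la T_u, Y^{\la'}T_{u'}) = 0 \quad\text{unless $\la' \le \la$ in the
dominance order.}
\end{equation*}
Let $\CW$ be the subcategory generated by the $Y^\la$. From (1.2.3) we get
morphisms
\begin{equation*}
\tag{1.3.2}
Y_{i+1}T_i(-1) \to T_iY_i, \qquad T_iY_{i+1}(-1) \to Y_iT_i,
\end{equation*}
whose cones have the form $Y_{i+1}/\alpha$. Consequently $T_uY^\la$ and
$Y^{u\la}T_u$ are isomorphic, up to internal shift, modulo the objects
$Y^\mu T_{u'}$ with $u' < u$.

Let $\CalD^{[a,b]}$ be generated by the $\nabla_w$ with $w = z^\la u$ and
$a \le \la_i \le b$. These $w$ form a lower set in the Bruhat order, so
$\nabla_w$ may be replaced by $\Delta_w$ or by $J_w$. The intervals add
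under tensor product and change sign under duality. We also write
$\CalD^{\ge a}$ and $\CalD^{\le b}$.

Let $L = (n_1, \dots, n_r)$ be a composition of $n$, and $\hW_L \subset \hW$
the product of the groups attached to its blocks. The product of their braid
groups maps to that of $\hW$ by a homomorphism $\iota$ which respects the
$T_i$ and the $Y_i$. We recall the standard property of positive elements:
\par\medskip\noindent
(1.3.3) \ $\iota(\nabla_w) = \nabla_w$ if $w = z^\la u \in \hW_L$ and
$\la_i \ge \la_j$ whenever $i < j$ lie in different blocks. With the
opposite inequalities, $\iota(\Delta_w) = \Delta_w$.
\par\medskip
An object is {\it $\nabla$-filtered} if it is an iterated extension of
objects $\nabla_w(k)$. It is {\it good} if it is a direct summand of an
iterated extension of objects $J_w(k)$. Both classes are stable under right
multiplication by $\CS$. Such a complex $M$ has cohomology only in degree 0,
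and this cohomology is a lattice $H(M)$.

\begin{lem}
Suppose that $M, N$ are both $\nabla$-filtered, or both good. Then
$\Hom^i(M,N) = 0$ for $i < 0$, and $\Hom^0(M,N) = \Hom(H(M), H(N))$.
\end{lem}

\begin{proof}
Multiplication by $Y^\mu$ reduces the second case to the first. By (1.2.2)
and induction on the filtration, $\Hom(1,N)$ is concentrated in degree 0,
where it equals $\Hom(R,H(N))$. By adjunction the same holds with $1$
replaced by any $B \in \CS$. Finally, $M$ is a complex in degrees $\le 0$
which resolves $H(M)$.
\end{proof}

\para{1.5.}
By the lemma, mapping spaces between good objects are discrete and are
computed on lattices. Also, an exact functor on $K^b(\CS)$ is determined by
its restriction to $\CS$. So functors and transformations whose values on
$\CS$ are good lift uniquely from lattices, together with all their higher
coherences.

As a first application, let $\CalD_L$ be the tensor product of the
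$\CalD_{n_j}$. The iterated extensions of the $J_w(k)$, $w \in \hW_L$, are
stable under right multiplication by the $B_{s_i}$ inside the blocks, and by
$\iota(\w_j)^{\pm 1}$, where $\w_j$ is the rotation of the $j$-th block.
Hence all products of these objects are good, and $H$ identifies the
additive category they generate with the Soergel category of $\hW_L$. We
obtain monoidal functors $\iota : \CalD_L \to \CalD$, transitive in $L$
(cf.\ [MMV] for the usual realization).
\par\medskip\noindent
(1.5.1) \ Let $M, N \in \CalD_L$ have winding numbers $d, d' \in \ZZ^r$. Then
$\Hom(\iota M, \iota N)$ vanishes unless $d' \le d$, and it equals
$\Hom(M,N)$ if $d' = d$.
\par\medskip
The first assertion follows from (1.3.1). For the second we may take $M = 1$
and $N = \nabla_w$. Choose $\mu$ constant on blocks, with large decreasing
gaps. By (1.3.3), $\Hom(1,\iota\nabla_w) =
\Hom(\nabla_{z^\mu}, \nabla_{z^\mu w})$, and the length of $z^\mu w$ exceeds
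that of $z^\mu$ by the length of $w$ in $\hW_L$. So this complex vanishes
for $w \ne 1$.

\para{1.6.}
Put $\BZ_j = R[u]/\prod_{i \le j}(u - x_i^e)$, with equal left and right
actions of $R$. We make it a lattice by giving the component $u = x_i^e$ the
label $z^{e\ve_i}$. Put $\BZ = \BZ_n$. The polynomial
$P(u) = \prod_{i \le n}(u - x_i^e)$ has invariant coefficients. So for every
lattice $M$ we have
\begin{equation*}
\BZ \otimes_R M = M[u]/P(u) = M \otimes_R \BZ.
\end{equation*}
This isomorphism respects the labels. We call it the flip.

\begin{prop}
There is an object $Z \in \CalD$ with $H(Z) = \BZ$, which is an iterated
extension of $Y_j^e(-e(j-1))$ for $1 \le j \le n$, with $Y_1^e$ as a
quotient. Moreover $BZ \simeq ZB$ for all $B \in \CS$.
\end{prop}

\begin{proof}
We first show the following.
\par\medskip\noindent
(1.7.1) \ Let $r \in \hW$ be a reflection with root $\alpha$, and suppose
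$rw < w$. For $B \in \CS$, any morphism $B \to R_w$ is congruent modulo
$\alpha$ to a morphism $B \to R_{rw}$.
\par\medskip
Write $w = vsv'$ reduced, with $r = vsv\iv$. There is a triangle
$\nabla_v\nabla_{v'}(-1) \to \nabla_vB_s\nabla_{v'} \to \nabla_w$, whose
first term lies in degrees $\le 0$. By Lemma 1.4 our morphism comes from
$B \to \nabla_w$, and this lifts to the middle term. The lattice of the
middle term consists of the pairs in $R_{rw}\oplus R_w$ which are congruent
modulo $\alpha$. This gives (1.7.1).

Take $\mu$ deep and put $w_j = z^{\mu + e\ve_j}$. Fix $i < j$ and put
$a = w_j(i)$. Choose $b \equiv j \pmod n$ with $a < b < a+ne$. Let $r$ and
$r'$ be the reflections $(a,b)$ and $(b, a+ne)$. Since $\mu_i \gg \mu_j$, we
have $w_j < rw_j < r'rw_j = w_i$. Both reflections have the root
$x_a - x_b$. As $b$ varies, this root runs over all the linear factors of
$x_i^e - x_j^e$. Therefore, modulo any one such factor, each morphism
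$B \to R_{w_i}$ is congruent to a morphism $B \to R_{w_j}$.

Now $\BZ_j$ is the fibre product of $\BZ_{j-1}$ and $R$ over $R/D$, where
$D = \prod_{i<j}(x_j^e - x_i^e)$. Let $\vf : B \to R_{z^\mu}\BZ_{j-1}$ be a
morphism. As $D$ is a product of distinct linear forms, the previous
paragraph shows that the induced map $B \to R/D$ factors through $B^{w_j}$.
This module is free, so $\vf$ lifts to $R_{z^\mu}\BZ_j$. Thus every functor
$\Hom(B,-)$ is exact on
\begin{equation*}
0 \to R_{w_j}(-e(j-1)) \to R_{z^\mu}\BZ_j \to R_{z^\mu}\BZ_{j-1} \to 0.
\end{equation*}
By induction and the horseshoe lemma, $R_{z^\mu}\BZ_j = H(N_j)$, where $N_j$
is an extension of $N_{j-1}$ by $\nabla_{w_j}(-e(j-1))$. We put
$Z = Y^{-\mu}N_n$.

By Lemma 1.4, $Z$ commutes with the $Y^\la$. It remains to show that
$T_iZT_i\iv$ is good. Indeed it is then isomorphic to $Z$, so $Z$ commutes
with all braids. It follows that $B_{s_i}Z$ is good, and hence isomorphic to
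$ZB_{s_i}$. Now $T_i$ commutes with $Y_j$ for $j \ne i, i+1$. By Lemma 1.4,
the remaining subquotient of $Z$ is, up to shift, the image under $\iota$ of
the object $Z$ for $n = 2$. So we may assume $n = 2$. Since $T_1 = Y_2\w\iv$,
it is enough to show that $\w Z\w\iv$ is good.

Let $a$ and $b$ be the two elements of length $e$ in
$\langle s_0, s_1\rangle$, named so that $Y_1^e = \nabla_a\w^e$ and
$Y_2^e = \Delta_b\w^e$. The cone $K_a$ of the canonical map
$\Delta_a(-e) \to \nabla_a$ involves only labels of length $< e$, and so
does $K_b$. These labels have distinct images in the dihedral group
$G(e,e,2)$, so forgetting them is fully faithful. For Soergel bimodules of
that dihedral group, the braid relation and (1.2.2) give $K_a \simeq K_b$.
Hence $K_a \simeq K_b$ in $\CalD$. Let $Z'$ be the fibre of
$\nabla_a\oplus\nabla_b \to K_a$. It is an extension of $\nabla_a$ by
$\Delta_b(-e)$, and also of $\nabla_b$ by $\Delta_a(-e)$. The cohomology of
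$K_a$ is $R/(x_1^e - x_2^e)$, so the first description gives
$Z'\w^e \simeq Z$. Since $\w$ exchanges $a$ and $b$, the second shows that
$\w Z\w\iv$ is good.
\end{proof}

\section{The Hecke category associated to $G(e,p,n)$}

\para{2.1.}
All tensor products of $Z^\vee$ and objects of $\CS$ are good. By 1.5, the
flip makes $Z^\vee$ an object of the centre of $\CalD$. Its tensor powers span
a braided subcategory with discrete mapping spaces. The braiding is again
the flip, so it is symmetric. Thus $\CalD$ is an algebra over the symmetric
monoidal category of Schur functors, and we may extend scalars to the
commutative algebra $A = A_n = \bigoplus_k\Sym^kZ^\vee$. This gives a
monoidal category $\CalD^+$, generated by the objects of $\CalD$, with
\begin{equation*}
\Hom_+(M,N) = \bigoplus_{k \ge 0}\Hom_{\CalD}(M, \Sym^kZ^\vee\otimes N).
\end{equation*}
The $k$-th summand raises the winding number by $ek$. The map
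$Y_1^{-e} \to Z^\vee$ gives a morphism $1 \to Y_1^e$ in $\CalD^+$. Let $K$ be
its cone, and $\CI$ the two-sided ideal generated by $K$. We define
\begin{equation*}
\CH_n = \CalD^+/\CI.
\end{equation*}
This is a rigid monoidal category, graded by the winding number modulo $e$.
For a divisor $p$ of $e$ and $W = G(e,p,n)$, the {\it Hecke category}
$\CH(W)$ is the part of $\CH_n$ with winding number divisible by $p$.

Multiplication by $\z^{-j}$ in internal degree $j$ defines an isomorphism
$\gamma_M : M \to \pi M\pi\iv$, which is natural for morphisms of degree 0.
On $\BZ$ it agrees with the flip. Hence it extends to $\CalD^+$ and $\CH_n$.

\begin{thm}
\begin{enumerate}
\item
For $G \in \CalD^{[0,e-1]}$ and $N \in \CalD^{\ge 0}$ we have
$\Hom_{\CH_n}(G,N) = \Hom_+(G,N)$. The objects $Y^\la T_u$, with
$0 \le \la_i < e$ and $u \in \FS_n$, form a basis of $\CH_n$.
\item
$K_0(\CH_n)$ is the Ariki--Koike algebra over $\ZZ[t,t\iv]$ with the relation
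$Y_1^e = 1$. Thus $K_0(\CH(W))$ is the corresponding Hecke algebra of $W$.
\end{enumerate}
\end{thm}

\begin{proof}
The cone of $A \to AY_1^e$ is the sum of the objects
$Y_1^e\Sym^k(Z^\vee/Y_1^{-e})$. They are iterated extensions of shifts of
$Y^\la$ with $\la_1 = e$ and $\la_i \le 0$ for $i > 1$. By (1.3.3) for
$L = (1,n-1)$, they lie in the subcategory generated by the
$\nabla_{z^\mu u}$ with $\mu_1 = e$. So (1.2.2) gives $\Hom_+(M,K) = 0$ for
$M \in \CalD^{\le e-1}$. Let $\CI^{\ge 0}$ be generated by the $MKN$ with
$M, N \in \CalD^{\ge 0}$. Since $M^\vee GN^\vee \in \CalD^{\le e-1}$, we get
$\Hom_+(G, \CI^{\ge 0}) = 0$.

Next, $\CalD^{[0,e-1]}$ and $\CI^{\ge 0}$ generate the part $\CalD^{+,\ge 0}$ of
$\CalD^+$ spanned by $\CalD^{\ge 0}$. Indeed, the subcategory they generate is
stable under multiplication by $T_1^{\pm 1}, \dots, T_{n-1}^{\pm 1}$ on both
sides. So it suffices to treat $Y^\la$ with $\la$ dominant. If
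$\la_1 \ge e$, then $Y^\la \simeq Y^{\la - e\ve_1}$ modulo $\CI^{\ge 0}$, and
we use induction on $|\la|$.

This proves (i) for the monoidal category $\CalD^{+,\ge 0}/\CI^{\ge 0}$. In it
$Y_1$, and hence $\pi$, is invertible. Now $\CalD^+$ and $\CI$ are the unions
of $\pi^{-k}\CalD^{+,\ge 0}$ and $\pi^{-k}\CI^{\ge 0}$. So $\CH_n$ is the
colimit of copies of this category along the equivalence $\pi$, and (i)
follows. The Ariki--Koike algebra surjects onto $K_0(\CH_n)$, and both are
free of rank $e^nn!$. This gives (ii).
\end{proof}

\para{2.3.}
Let $L = (m,n-m)$. The surjection $\BZ_n \to \BZ_m$ gives a map of algebras
$\iota(A_m) \to A_n$ compatible with the flips. Only good objects are
involved, so by 1.5 extension of scalars defines a monoidal functor
$\CalD_m^+\otimes\CalD_{n-m} \to \CalD_n^+$. It maps $K$ to $K$. We obtain
transitive monoidal functors
\begin{equation*}
\CH_m \otimes \CalD_{n-m} \to \CH_n,
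\end{equation*}
which we omit from the notation. In particular $Y_{n+1}$ centralizes $\CH_n$
in $\CH_{n+1}$, and $T_n$ centralizes $\CH_{n-1}$.

Let $\CP_j$ and $\CQ$ be the subcategories of $\CH_{n+1}$ generated by
$\CH_nY_{n+1}^j$ and by $\CH_nT_n\CH_n$, with $\CQ = 0$ if $n = 0$. Let
$\pr$ be the right adjoint of $\CH_n \to \CH_{n+1}$, with values in
ind-objects. By rigidity it is a functor of $\CH_n$-bimodules. We have the
following Mackey formula.

\begin{prop}
The subcategories $\CP_0, \CQ, \CP_1, \dots, \CP_{e-1}$ form a
semiorthogonal decomposition of $\CH_{n+1}$. Multiplication gives
equivalences of bimodules
\begin{equation*}
\CH_n\otimes\Perf(\CC[x_{n+1}]) \simeq \CP_j, \qquad
\CH_n\otimes_{\CH_{n-1}}\CH_n \simeq \CQ.
\end{equation*}
Moreover $\pr(T_n\iv) = 0$.
\end{prop}

\begin{proof}
Write $T = T_n$ and $Y = Y_{n+1}$. Since $Y^jT\iv = Y^{j-1}TY_n$, induction
shows that $Y^jT$ is generated by $\CQ, \CP_1, \dots, \CP_j$. Hence our
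subcategories generate $\CH_{n+1}$.

By Theorem 2.2, a basis object of positive winding number has no morphisms
to $1$ or $T^{\pm 1}$. Together with (1.2.2), this gives
\begin{gather*}
\tag{2.4.1}
\pr(1) = \CC[x_{n+1}]\otimes 1, \qquad \pr(T\iv) = 0, \\
\pr(Y^{-j}) = \pr(Y^{-j}T) = 0 \qquad (0 < j < e).
\end{gather*}
The semiorthogonality and the first equivalence follow.

For the second equivalence, we must show that the natural map
$\pr'(h) \to \pr(T\iv hT)$ is invertible for $h \in \CH_n$, where $\pr'$ is
the right adjoint of $\CH_{n-1} \to \CH_n$. Both sides are functors of
$\CH_{n-1}$-bimodules. By the generation statement and duality, it suffices
to take $h = 1$, $T_{n-1}\iv$, or $Y_n^{-j}$ with $0 < j < e$. For $h = 1$
the map is $x_n \mapsto x_{n+1}$. In the other cases $\pr'(h) = 0$. We have
$T\iv T_{n-1}\iv T = T_{n-1}T\iv T_{n-1}\iv$, which is killed by $\pr$.
Finally, $T\iv Y_n^{-j} = Y\iv TY_n^{1-j}$. By induction $T\iv Y_n^{-j}T$ is
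generated by the objects $Y_n^{-a}Y^{-b}$ and $Y_n^{-a}Y^{-b}T$ with
$1 \le b \le j$. These too are killed by $\pr$.
\end{proof}

\section{The trace of Frobenius}

\para{3.1.}
From now on $q \in \CC^*$ is not a root of unity; for example, $q$ is a prime
power. We forget the internal grading, and let $F$ be the monoidal
automorphism which multiplies morphisms of internal degree $j$ by $q^{-j}$.
Let $\CT_n$ and $\CU_n = \CU_n(q)$ be the categorical traces of $F$ on
$\CalD_n$ and $\CH_n$. We call $\CU_n$ the {\it category of unipotent
representations}.

We recall the general properties of traces (see [GKRV], [GHW]). The trace is
generated by objects $[M]$, which are exact in $M$ and satisfy
$[F(h)N] \simeq [Nh]$. Its morphisms are given by the coend
\begin{equation*}
\tag{3.1.1}
\Hom([M],[N]) = \int^h\Hom(Mh, F(h)N).
\end{equation*}
This is a twisted Hochschild homology. It makes sense for $h$ in any
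bimodule category. It is functorial for bimodule functors, additive for
triangles of such functors and for semiorthogonal decompositions, and it
turns tensor products of bimodules into composition. A morphism
$f : Mh \to F(h)N$ has a class $\ch(h,f) : [M] \to [N]$, which is additive
and multiplicative in $(h,f)$. A graded central object $C$ gives a natural
endomorphism $\ch(C)$ of the identity.

For $\CalD_n$, by (1.2.2), the complex (3.1.1) has a filtration with quotients
\begin{equation*}
\tag{3.1.2}
\Hom(M\Delta_v, \nabla_vN)\otimes^{L}_{R\otimes R}R \qquad (v \in \hW),
\end{equation*}
where one action of $R$ is twisted by $F$. For $\CH_n$ there is a finite
filtration of the same kind, coming from Theorem 2.2. The graph of an
element of $G(e,1,n)$ meets the graph of $F$ only at the origin. Hence the
morphism complexes of $\CU_n$ have finite-dimensional cohomology. For the
same reason, cyclicity shows that linear forms act by zero on $[b]$ for a
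braid $b$. Thus
\begin{equation*}
\tag{3.1.3}
[b/\alpha] \simeq [b]\oplus[b][1].
\end{equation*}

\para{3.2.}
The objects $Y^\la$ commute with each other by the isomorphisms which are
the identity on lattices. So $y_i = \ch(Y_i)$ are commuting automorphisms of
$[Y^\la]$. We put
\begin{equation*}
\tag{3.2.1}
q_i = q\z^{\la_i}, \qquad X_i = q_1\cdots q_{i-1}\,y_i.
\end{equation*}
If $P \in \Perf(R)$ is graded and equivariant under conjugation by $Y^\la$,
its class is a scalar $\chi_\la(P)$. For example $\chi_\la(R(-1)) = q$ and
$\chi_\la(R/x_i) = 1 - q_i$.

Conjugation by $\pi\iv$ multiplies morphisms of degree $j$ by $\z^{-j}$. So
$[M] \mapsto [\pi^kM]$ defines an {\it Ennola equivalence}
\begin{equation*}
\tag{3.2.2}
\CU_n(q\z^k) \simeq \CU_n(q),
\end{equation*}
and similarly for $\CT_n$. It preserves the $q_i$ and the $X_i$.

For a graded object $M$ we have two automorphisms of $[M]$, both natural for
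morphisms of degree 0. The first is the rotation $\theta$, given by
$[M] \simeq [F(M)] \simeq [M]$. It is the Frobenius endomorphism of $[M]$,
and equals $\ch(M)$ if $M$ is a braid. The second is
$\varPi = \ch(\pi,\gamma_M)$. Replacing $M$ by $M(-1)$ multiplies $\theta$ by
$q$ and $\varPi$ by $\z\iv$.

The proof of the next lemma uses relations of the kind found in [GN].

\begin{lem}
Let $\tau$ be an exact functor from $\CT_n$ to bounded complexes of vector
spaces. If $\tau[Y^\la] = 0$ for all $\la$, then $\tau = 0$.
\end{lem}

\begin{proof}
We may assume $n \ge 2$. By induction on $n$, applied to one block at a
time, $\tau$ kills the image of $\CalD_L$ for every proper $L$. By (1.3.2),
modulo terms with shorter $u$, a cyclic shift of a reduced word for $u$
changes $[Y^\la T_u]$ only by changing $\la$. Cyclic shifts and braid moves
bring a word in $\FS_n$ to a non-reduced word or to a Coxeter element of a
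parabolic subgroup. So it suffices to prove that $V = \tau[Y^\la c]$
vanishes, where $c = T_1\cdots T_{n-1}$.

Moving $Y^\mu$ once around $c$ replaces $\la$ by $\la + c\mu - \mu$. Hence
$V$ depends only on $k = |\la|$. By (1.2.3) it is unchanged if some $T_i$ is
replaced by $T_i\iv$. After twisting $\tau$ by a power of $\pi$, we may
assume $k > 0$.

Put $c' = T_1\cdots T_{n-2}$, $\sigma_i = T_i\cdots T_{n-1}$ and
$b_i = Y_i^k\sigma_ic'\sigma_i\iv$. Then $b_n = Y_n^kc'$ and
$b_1 = Y_1^kT_2\cdots T_{n-1}$ are killed by $\tau$. By (1.3.2) there is a
morphism $Y_{i+1}^k \to T_i\iv Y_i^kT_i$, and it induces
$[b_{i+1}] \to [b_i]$. The cone of the latter is an iterated extension of
$k$ objects of the form $[Y^\mu\sigma_{i+1}c'\sigma_i\iv/\alpha]$. Here
$\sigma_{i+1}c'\sigma_i\iv$ is $c$ with $T_i$ replaced by $T_i\iv$. By
(3.1.3), the zero complex is therefore an iterated extension of $k(n-1)$
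copies of $V\oplus V[1]$. Looking at the lowest cohomology group, we get
$V = 0$.
\end{proof}

\begin{lem}
Let $C$ be a graded central object of $\CalD_n$. Then $C \in \CW$, so that
$\ch(C)$ acts on $[Y^\la]$ by
$c_\la = \sum_\rho\chi_\la(\gr_{z^\rho}C)\,y^\rho$. Regard $c_\la$ as a Laurent
polynomial in the $X_i$.
\begin{enumerate}
\item
$c_\la$ is symmetric in the pairs $(\la_i, X_i)$.
\item
If $\la_2 = \la_1 + 1$, then
$c_\la(q_2a, a, X_3, \dots) = c_\la(a, q_1a, X_3, \dots)$.
\end{enumerate}
\end{lem}

\begin{proof}
For the first assertion we argue as in [AB]. Choose $u$ of maximal length
such that $\gr_{z^\rho u}C \ne 0$ for some $\rho$. Conjugating by $Y^\mu$,
we see that the same holds for $\rho + \mu - u\mu$, for every $\mu$. Only
finitely many multiplicities are nonzero, so $u = 1$.

Let $L$ have one block of size 2 and all other blocks of size 1. By (1.5.1),
taking the associated graded object for the winding numbers is a functor of
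$\CalD_L$-bimodules. It sends $C$ to a central object of $\CalD_L$ with the same
$c_\la$. The blocks of size 1 only contribute free variables. So we may
assume $n = 2$. By (3.2.2) we may assume $\la = (0,k)$ with $k \ge 0$. Write
$T = T_1$, and use primes for the operators on $[Y_1^k]$.

Let $f : Y_2T(-1) \to TY_1$ be as in (1.3.2). Its $k$-th iterate defines
$\phi = \ch(T,f^k) : [Y_2^k] \to [Y_1^k]$. The morphism $f$ commutes with
$f^k$, and its cone lies in $\CW$. Hence $\phi$ intertwines $qy_2$ with
$y_1'$, modulo the part of (3.1.1) which comes from $h \in \CW$. By the
naturality of $\varPi$, it intertwines $\z^{-k}y_1y_2$ with $y_1'y_2'$. In
other words, it intertwines $(X_1,X_2)$ with $(X_2',X_1')$.

By (1.3.2), the functor $h \mapsto Y_2^{-k}F(h)Y_1^k$ preserves the kernel
of $\gr_{z^\rho s_1}$. So $\gr_{z^\rho s_1}$ induces a linear form on
$\Hom^0([Y_2^k],[Y_1^k])$, which kills the part coming from $\CW$. This form
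is nonzero on $\phi y^{\rho'}$ exactly when $\rho' = \rho$. Since $\ch(C)$
commutes with $\phi$, (i) follows.

For (ii) take $k = 1$, so that $Y_2 = T\w$ and $Y_1 = \w T\iv$. Conjugation
by $\w$ preserves lengths and fixes only the elements of length zero. Hence
(3.1.2) gives
\begin{equation*}
\End[\w] = \CC[a^{\pm 1}], \qquad
\Hom([\w],[T\iv\w]) = \Hom([\w T],[\w]) = 0,
\end{equation*}
where $a = \ch(\w)$. Consider the morphisms $\w(1) \to Y_2[1]$ and
$Y_1 \to \w(-1)[1]$ obtained from (1.2.3). By the above vanishing and
(3.1.3), their images in $\CT_2$ are not torsion over $\CC[a^{\pm 1}]$. On
$[\w]$ we have $\theta = a$ and $\varPi = a^2$. So the first morphism
intertwines $(q\iv a, \z a^2)$ with $(y_2, y_1y_2)$. The second intertwines
$(y_1', y_1'y_2')$ with $(qa, \z\iv a^2)$. Thus $\ch(C)$ acts on $[\w]$ both
by $c_{(0,1)}(q\z a, a)$ and by $c_{(1,0)}(qa, a)$. With (i), this gives
(ii).
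\end{proof}

\para{3.5.}
The functor $[M] \mapsto [MY_{n+1}^k]$ from $\CU_n$ to $\CU_{n+1}$ is denoted
by $E_k$. We call $E = E_0$ Harish-Chandra induction, and write $E^*$ for
its right adjoint. On objects of winding number $d$, the functor $E$ has the
natural automorphism $X = q^n\z^d\ch(Y_{n+1})$. On $E[Y^\la]$ this is
$X_{n+1}$. By Proposition 2.4, for $S, S' \in \CU_n$ we have
\begin{equation*}
\tag{3.5.1}
\Hom(ES,ES') = \Hom(S,EE^*S')\oplus\bigoplus_{j=0}^{e-1}X^j\Hom(S,S').
\end{equation*}
The bimodule functor $\tr(h) = \pr(h/x_{n+1})$ takes values in $\CH_n$. It
induces a map $\ve : \End(ES) \to \End(S)$. For each $r$, $\ve(X^r)$ is a
natural endomorphism of the identity of $\CU_n$, since it comes from the
central object $\tr(Y_{n+1}^r)$. The following formula is the heart of the
classification.

\begin{prop}
On $[Y^\la] \in \CU_n$ we have
\begin{equation*}
\sum_{r \ge 0}\ve(X^r)\xi^r = \frac{1}{1-\xi^e}\prod_{i=1}^n
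\frac{(1 - X_i\xi)(1 - q\iv q_iX_i\xi)}{(1 - q_iX_i\xi)(1 - q\iv X_i\xi)}.
\end{equation*}
\end{prop}

\begin{proof}
Define $\tr$ in the same way for $\CalD_n \to \CalD_{n+1}$, and put
$C_r = \tr(Y_{n+1}^r)$. By (1.3.3), for $k \gg 0$,
\begin{equation*}
\Hom(\Delta_v, C_r) =
\Hom(\Delta_{vz^{k\ve_{n+1}}}, Y_{n+1}^{k+r}/x_{n+1}).
\end{equation*}
This vanishes unless $v = z^\mu u$ with $\mu_i \ge 0$ and $|\mu| = r$. So
$C_r$ is a central object of $\CalD_n$ which lies in $\CalD^{\ge 0}$, and
$C_r = 0$ for $r < 0$. Let $c_{r,\la}$ be its polynomial, and put
$g_{r,\la} = (q_1\cdots q_n)^rc_{r,\la}$. This is a homogeneous polynomial of
degree $r$ in the $X_i$, and it satisfies (i) and (ii) of Lemma 3.4.

Put $\varPhi_\la = \sum_\nu\chi_\la(\Hom(Y^\nu,1))y^\nu$. By (1.3.1) it is a
power series in the $y_i/y_{i+1}$. By adjunction,
\begin{equation*}
\tag{3.6.1}
\varPhi_{(\la,0)} = \varPhi_\la\sum_rc_{r,\la}\,y_{n+1}^{-r}.
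\end{equation*}
By (1.5.1), setting $y_1 = 0$ in $\varPhi_\la$ amounts to omitting the first
strand. So setting $X_1 = 0$ in $g_{r,\la}$ amounts to omitting the pair
$(\la_1,X_1)$. Together with the symmetry, this shows that $g_{r,\la}$ is
given, for all $n$ and $\la$, by one polynomial $g_r$ in the power sums
$p_{j,k} = \sum_{\la_i = k}X_i^j$ with $j \le r$. Here we let $k$ run over a
large finite interval.

By Lemma 3.4 (ii), for all $a$ and $k$, the polynomial $g_r$ is invariant
under the translation which adds $((q\z^{k+1})^j - 1)a^j$ to $p_{j,k}$ and
subtracts $((q\z^k)^j - 1)a^j$ from $p_{j,k+1}$, for all $j$ at once. These
translations span the common kernel of the linear forms
\begin{equation*}
P_j = \sum_k((q\z^k)^j - 1)p_{j,k} = \sum_i(q_i^j - 1)X_i^j.
\end{equation*}
Hence $g_r$ is a polynomial in the $P_j$. In particular, it is determined by
the case $\la = 0$.

In that case $\chi_0$ is the graded rank at $t = q$. So $\varPhi_0$ is the
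generating function of the standard trace of the affine Hecke algebra on the
Bernstein elements. By Opdam's formula [O, Theorem 1.14],
\begin{equation*}
\varPhi_0 = \prod_{i<j}\frac{(1 - X_i/X_j)^2}{(1 - qX_i/X_j)(1 - q\iv X_i/X_j)}.
\end{equation*}
With (3.6.1) this gives
$\sum g_r\xi^r = \exp\bigl(\sum_j(1 - q^{-j})P_j\xi^j/j\bigr)$, which is the
product in the proposition.

It remains to pass to $\CH_n$. By Theorem 2.2 (i), $\tr(Y_{n+1}^r)$ may be
computed in $\CalD^+$ for $r \ge 0$. The canonical filtration of $A_{n+1}$ by
the exponent of $Y_{n+1}$ has quotients $A_nY_{n+1}^{-ej}(enj)$, $j \ge 0$.
So in $\CH_n$ the object $\tr(Y_{n+1}^r)$ has an equivariant filtration with
quotients $C_{r-ej}(enj)$. Since $(q_1\cdots q_n)^e = q^{en}$, we get
$\ve(X^r) = \sum_jg_{r-ej}$.
\end{proof}

\section{Unipotent representations associated to $G(e,p,n)$}

\para{4.1.}
Consider the set of numbers $\z^jq^l$, with $0 \le j < e$ and $l \in \ZZ$. We
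call $j$ the row and $l$ the level. Let $\La_0$ be the subset where
$l \le 0$. A {\it symbol} is a subset $\La$ such that $\La\setminus\La_0$ and
$\La_0\setminus\La$ are finite and of the same size. Its elements are called
beads, and the other numbers are called holes. The rank $n$ and the defect
$d \in \ZZ/e\ZZ$ are defined by
\begin{equation*}
\prod_{a \in \La\setminus\La_0}a\prod_{a \in \La_0\setminus\La}a\iv = \z^dq^n.
\end{equation*}
Listing the levels in each row, we obtain the $e$-symbols of [M] whose
number of entries is divisible by $e$, up to shift. Let $c_j$ be the excess
of beads in row $j$, compared with $\La_0$. The symbols with all $c_j = 0$
correspond to the $e$-partitions of $n$.

A {\it move} $(k,a)$ of slope $k \in \ZZ$ takes a bead $a$ to a hole
$q\z^ka$. A {\it path} of type $\la$ is a sequence of moves $(\la_i,a_i)$,
$1 \le i \le n$, starting from $\La_0$. Any symbol other than $\La_0$ has a
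hole on some level and a bead on the next. So every symbol of rank $n$ is
the end of a path.

An object $S$ is {\it exceptional} if $\Hom(S,S) = \CC$. We say that a
category is semisimple if it is generated by finitely many mutually
orthogonal exceptional objects. These are its simple objects, and they are
defined up to shift.

\begin{thm}
The category $\CU_n$ is semisimple. Its simple objects $S_\La$ are
parametrized by the symbols of rank $n$. The object $E_kS_\La$ is the direct
sum of shifts of the $S_{\La'}$, each taken once, where $\La'$ is obtained
from $\La$ by a move $(k,a)$. On this summand, $X_{n+1}$ acts by $a$.
\end{thm}

\begin{proof}
We prove the following by induction on $n$, for all $q$ at once.
\par\medskip\noindent
(4.2.1) \ $[Y^\la]$ is a direct sum of exceptional objects, one for each
path of type $\la$, on which $X_i = a_i$. Two such objects are isomorphic up
to shift if their paths have the same end, and are orthogonal otherwise.
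They generate $\CU_n$.
\par\medskip
The case $n = 0$ is trivial. For a symbol $\La$, let $\La^+$ be the set of
beads $a$ such that $qa$ is a hole. Let $\La^-$ be the set of holes $a$ such
that $qa$ is a bead. Then $|\La^+| = |\La^-| + e$. If $S$ is an exceptional
summand attached to a path ending at $\La$, the product in Proposition 3.6
telescopes to
\begin{equation*}
\tag{4.2.2}
\sum_r\ve(X^r)\xi^r =
\prod_{a \in \La^-}(1 - a\xi)\prod_{a \in \La^+}(1 - a\xi)\iv
\quad\text{on } S.
\end{equation*}

Assume (4.2.1) up to $n$, and let $S = S_\La \in \CU_n$. Then
$\Hom(S,EE^*S)$ lies in degree 0 and has dimension $|\La^-|$. By (3.5.1),
$\End(ES)$ lies in degree 0 and has dimension $|\La^+|$. By (4.2.2), every
$a \in \La^+$ is an eigenvalue of $X$. Hence $\End(ES) = \CC^{\La^+}$, and
$ES$ is a sum of exceptional objects indexed by $\La^+$. This is the first
assertion of (4.2.1) for $n+1$ when $\la_{n+1} = 0$. The general case
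follows from (3.2.2).

The function (4.2.2) determines $\La$, and the $\ve(X^r)$ are natural. So
summands in $\CU_{n+1}$ with different ends are orthogonal. Next we show the
following.
\par\medskip\noindent
(4.2.3) \ Let $S \in \CU_{n+1}$ be such a summand, with end $\La$. If
$\La^- \ne \emptyset$, then $S$ is a direct summand of an object $EM$.
\par\medskip
Suppose that it is not. Then the counit induces the zero map
$\Hom^0(S,EE^*S) \to \End^0(S)$. Write $T = T_{n+1}$. Each of the bimodule
functors $a\otimes b \mapsto aT^{\pm 1}b$ induces a map
$\Hom^0(S,EE^*S) \to \End^0(ES)$. By (1.2.3) the two maps are proportional,
up to a multiple of the counit. So they have the same image $I$, which has
codimension $e$ by (3.5.1). Since $Y_{n+2}T\iv = TY_{n+1}$, we have
$XI \subset I$. Since $\pr(T\iv) = 0$, we have $\ve(I) = 0$. Thus the series
(4.2.2) has at most $e$ poles, and $\La^- = \emptyset$. This proves (4.2.3).

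It follows that $S$ is, up to shift, a summand whose path ends with a move
$(0,a)$, for some $a \in \La^-$. All such summands are isomorphic up to
shift. Indeed, if $a \ne a'$ lie in $\La^-$, then both moves can be undone,
and $a/a' \ne q^{\pm 1}$. The affine Hecke algebra $K_0(\CalD_2)$ acts on $E^2$
with $t = q$. Its intertwining element is invertible at $(a,a')$, and
exchanges the order of the two moves.

Now every symbol of rank $n+1$ is reached by a move of some slope $k$. By
(3.2.2), the above argument applies with $k$ in place of 0. So all the
summands with the same end are isomorphic up to shift.

The $S_\La$ are finite in number, and the morphism spaces are
finite-dimensional. So the subcategory they generate is admissible. If $M$
lies in its left orthogonal, Lemma 3.3 applies to $\Hom(M,-)$ and gives
$M = 0$. The theorem is proved.
\end{proof}

\begin{cor}
\begin{enumerate}
\item
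$S_\La$ is cuspidal, that is $E^*S_\La = 0$, if and only if each row $j$
consists of the levels $\le c_j$. In this case $\End(E^mS_\La)$ is the
Ariki--Koike algebra of $G(e,1,m)$ with parameters $q$ and
$\z^jq^{c_j}$ $(0 \le j < e)$.
\item
On the summand of $[Y^\la]$ attached to a path with end $\La$, the Frobenius
endomorphism $\theta$ acts by $\z^{f(\La)}q^{\sum\la_i(l_i - i + 1)}$. Here
$l_i$ is the level of $a_i$, and
\begin{equation*}
f(\La) = \frac12\Bigl(\sum_jj^2c_j - \bigl(\sum_jjc_j\bigr)^2\Bigr).
\end{equation*}
\item
The equivalence (3.2.2) fixes each symbol, regarded as a subset of $\CC^*$.
\end{enumerate}
\end{cor}

\begin{proof}
The affine Hecke algebra acts on $E^mS_\La$ through this Ariki--Koike
algebra, which is semisimple. By the theorem, the multiplicity spaces have
the spectra of its irreducible modules, each occurring once. This gives (i).
For (ii) we substitute $X_i = a_i$ in $\theta = y^\la$, and note that a move
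of slope $k$ from row $j$ changes $j^2$ by $2jk + k^2$. Statement (iii) is
clear.
\end{proof}

\para{4.4.}
Let $W = G(e,p,n)$ with $n \ge 1$, and let $\sigma$ be the image of
$z^{\ve_1}$ in $G(e,1,n)$. As in [S], we consider a coset $\sigma^kW$. Let
$\CU(\sigma^kW)$ be the trace of the automorphism
$h \mapsto Y_1^{-k}F(h)Y_1^k$ of $\CH(W)$. The group $\mu_p$ of $p$-th roots
of unity acts on symbols by multiplication.

\begin{thm}
The category $\CU(\sigma^kW)$ is semisimple. Its simple objects are
parametrized by the pairs $(\La,\phi)$, taken modulo $\mu_p$. Here $\La$ is a
symbol of rank $n$ with defect $d \equiv k \pmod p$, and $\phi$ is a
character of the stabilizer of $\La$ in $\mu_p$. For $p = e$, this is the
set of unipotent characters defined in {\rm [M]}.
\end{thm}

\begin{proof}
The category is generated by objects $[M]_0$, where $M \in \CH_n$ has
winding number $k$ modulo $p$. Its morphisms are the part of (3.1.1) with
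$h \in \CH(W)$. The functor $[M]_0 \mapsto [M]$ has a right adjoint, which
sends $[M]$ to $\bigoplus_{0 \le j < p}[Y_1^jMY_1^{-j}]_0$. Choose a finite
sum $M$ of such objects $Y^\la$ so that $[M]$ contains all the $S_\La$ with
$d \equiv k$. It follows that $[M]_0$ is a generator.

The cohomology algebra $B$ of $\End[M]$ is a product of graded matrix
algebras indexed by these symbols. It is also graded by the winding number
of $h$ modulo $p$, so $\mu_p$ acts on it. The cohomology algebra of
$\End[M]_0$ is $B^{\mu_p}$. The group $\mu_p$ scales all the $X_i$, so it
permutes the factors of $B$ as it permutes the symbols. Since $X_1$ is a
unit of degree 1, $B^{\mu_p}$ is Morita equivalent to $B\rtimes\mu_p$. The
theorem follows from Clifford theory for cyclic groups.
\end{proof}

\section{The Fourier transform}

\para{5.1.}
For a graded object $M$ of $\CH_n$, let $m^{i,j}$ be the dimension of the
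generalized eigenspace of $\theta$ on $\Hom^i(S_\La,[M])$ with eigenvalue
$\z^{f(\La)}q^j$. Put
\begin{equation*}
m_\La(M) = \sum_{i,j}(-1)^im^{i,j}t^j.
\end{equation*}
This is a $\ZZ[t,t\iv]$-linear trace on the Hecke algebra $K_0(\CH_n)$. Put
$\varTheta^\la = \prod(t^{i-1}Y_i)^{\la_i}$. The Hecke algebra is split
semisimple over $\CC(t)$, and the $\varTheta^\la$ span a maximal commutative
subalgebra. So a trace is determined by its values on them. In particular,
by Corollary 4.3 (ii), the other eigenvalues of $\theta$ contribute nothing
to the Euler characteristic.

\para{5.2.}
Consider the semi-infinite wedge space on vectors $v_a$, where
$a = \z^jq^l$. It has a basis $|\La\rangle$ indexed by the symbols. The rule
$v_a \mapsto t^{kl}v_{q\z^ka}$ extends to a derivation $e_k$. Put
\begin{equation*}
\hat v_{j,l} = e^{-1/2}\sum_{i=0}^{e-1}\z^{-ij}v_{\z^iq^l}.
\end{equation*}
Then $e_k\hat v_{j,l} = (\z^jt^l)^k\hat v_{j,l+1}$. For an $e$-partition
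$\alpha$, let $R_\alpha$ be the wedge of the $\hat v_{j,l}$ with
$l = \alpha_i^{(j)} - i + 1$, normalized so that
$R_\emptyset = |\La_0\rangle$. The coefficient $\{\La,\alpha\}$ of
$|\La\rangle$ in $R_\alpha$ is, up to a normalizing root of unity, a product
of minors of the matrix $e^{-1/2}(\z^{-ij})$, one for each level. This is
the form in which the Fourier transform is defined in [M].

Let $\chi_t^\alpha$ be the irreducible characters of the Hecke algebra. The
seminormal form expresses $\chi_t^\alpha(\varTheta^\la)$ as a sum over
standard tableaux. Hence
\begin{equation*}
\tag{5.2.1}
e_{\la_n}\cdots e_{\la_1}|\La_0\rangle =
\sum_\alpha\chi_t^\alpha(\varTheta^\la)R_\alpha.
\end{equation*}

\begin{thm}
The shifts of the $S_\La$ can be chosen so that, for all
$h \in K_0(\CH_n)$,
\begin{equation*}
m_\La(h) = \sum_\alpha\{\La,\alpha\}\chi_t^\alpha(h).
\end{equation*}
In particular, if $b$ is a braid with image $w \in G(e,1,n)$, the class of
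$[b]$ is $\sum_\alpha\chi^\alpha(w)R_\alpha$.
\end{thm}

\begin{proof}
A move $(k,a)$ ending at $\La$ has two signs. One is the parity of the shift
in Theorem 4.2, and the other is the sign in the wedge space. Let
$\eta(k,a)$ be their ratio. By 5.1 and (5.2.1), it suffices to arrange that
$\eta = 1$. By induction this holds in ranks less than $n$. We must show
that $\eta$ is constant on the moves ending at $\La$. For $n = 1$ this
follows from $Y_1^e \simeq 1$.

Let $\La''$ be a symbol two moves before $\La$, and let $l \le l'$ be the
levels from which these moves start. The multiplicity of $S_\La$ in the
image of $S_{\La''}\otimes[h]$, graded by $\theta$, is a trace $\tau$ on
$K_0(\CalD_2)$. After normalization, $\tau(\varTheta^{(k,k')})$ is a sum over
the paths with slopes $k, k'$ from $\La''$ to $\La$. Each path contributes
its sign times $t^{kl+k'l'}$ or $t^{kl'+k'l}$.

The square of the intertwining element is
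$\pm(\varTheta_1 - t\varTheta_2)(\varTheta_2 - t\varTheta_1)$. So this
polynomial annihilates the antisymmetric part of $\tau$. Therefore
\begin{equation*}
\tag{5.3.1}
\tau(\varTheta^{(k,k')}) - \tau(\varTheta^{(k',k)}) = (t^{k'} - t^k)\,g(k+k')
\end{equation*}
with $g(k+k') \in \CC(t)$. The left side has at most two monomials. Let
$k'-k$ grow while $k+k'$ is fixed. We find that $g = 0$ unless $l' = l+1$,
and that in this case $g(k+k')$ is an integer multiple of $t^{(k+k')l}$. The
same identity holds in the wedge space. Comparing the two, we obtain the
following rules for moves ending at $\La$.
\par\medskip
(a) \ Moves $(k,a)$, $(k',a')$ on different levels, with $k \ne k'$, have the
same $\eta$. Indeed, $g(k+k') = 0$, because other residues of the slopes
give no paths.
\par
(b) \ Let $a$ be a hole and $c$ a bead two levels higher. Then $\eta$ is
constant on all the moves which start at $a$ or end at $c$. Here we take for
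$\La''$ the symbol with $c$ moved down to $a$. Each intermediate position
gives exactly one path.
\par
(c) \ Consider moves $(k,a)$, $(k',a')$ on the same level, with distinct
sources and distinct targets. They have the same $\eta$ if
$k \not\equiv k' \pmod e$, by (5.3.1). They also have the same $\eta$ if
$k = k'$, by the intertwiner used in the proof of Theorem 4.2.
\par\medskip
If moves occur on two levels, (a) suffices. Suppose that they all start from
the level $l$. If the level $l-1$ has a hole, then the level $l$ has no
beads, and (b) and (c) suffice. The same applies if the level $l+2$ has a
bead. Otherwise $\La$ differs from $\La_0$ by $n$ holes on level 0 and $n$
beads on level 1. If $n \ge 3$, then (c) suffices. Indeed, the graph of
disjoint moves is connected, and each move has a neighbour of a different
slope modulo $e$.

Finally let $n = 2$. The function $N(k,k') = m_\La(\varTheta^{(k,k')})$ takes
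finitely many values, and it is a combination of characters of the Hecke
algebra. So it is a combination of the functions $\z^{jk+j'k'}$ with
$j \ne j'$. Hence $N$ is periodic modulo $e$, and
$\sum_{k \bmod e}N(k,d-k) = 0$. By periodicity and (c), $\eta$ is constant on
each of the two matchings of the holes with the beads. These matchings have
opposite signs in the wedge space. So the vanishing of the sum shows that
the two constants agree.
\end{proof}

\section{Examples}

\para{6.1.}
We take $W = G(e,e,n)$ and the trivial coset. Cuspidal objects correspond to
the vectors $(c_0, \dots, c_{e-1})$, up to rotation, such that
\begin{equation*}
\sum c_j = 0, \qquad \sum jc_j \equiv 0 \pmod e, \qquad \sum c_j^2 = 2n.
\end{equation*}
For $e = 2$ these exist exactly when $n$ is an even square, as for
$SO_{2n}(\mathbf F_q)$. For $n = 4$, the eigenvalue $\z^{f(\La)}$ is $-1$.

For $n = 2$ and $e = 3, 4, 6$, Theorem 4.5 gives $3$, $6$ and $10$ simple
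objects. These are the numbers of unipotent representations in types $A_2$,
$B_2$ and $G_2$. The cuspidal ones are listed in Table 1. Their eigenvalues
of Frobenius are the known ones.

\begin{table}[h]
\caption{Cuspidal objects for $G(4,4,2)$ and $G(6,6,2)$}
\begin{center}
\begin{tabular}{|c||c|c|c|}
\hline
$e$ & rows with $c_j = -1$ & rows with $c_j = 1$ & $\z^{f(\La)}$ \\
\hline
4 & $0,1$ & $2,3$ & $-1$ \\
\hline
6 & $0,1$ & $3,4$ & $1$ \\
6 & $0,2$ & $3,5$ & $-1$ \\
6 & $0,1$ & $2,5$ & $\z^2$ \\
6 & $2,5$ & $0,1$ & $\z^4$ \\
\hline
\end{tabular}
\end{center}
\end{table}

\para{6.2.}
Let $W = G(3,3,3)$, which is not a Coxeter group. Then $\CU(W)$ has 12 simple
objects. Ten of them form the principal series, and they correspond to the
rows of Table 1 in [S]. The other two are cuspidal. They are given by
$(2,-1,-1)$ and $(-2,1,1)$, with eigenvalues of Frobenius $\z^2$ and $\z$.

\para{6.3.}
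We end with the link to Green functions. Take $q = 1$, where the trace plays
the role of unipotent character sheaves, and $[1]$ that of the
Grothendieck--Springer sheaf. By Theorem 2.2, the algebra $\End^0[1]$ in the
trace of $\CH(W)$ is free over $R$ on the classes $\ch(J_w)$. It is therefore
$R\rtimes W$. Up to a scalar factor, its graded Cartan matrix is the matrix
$\Omega'_0$ whose factorization defines the Green functions in [S, 4.3]. We
have not constructed a filtration of this trace by unipotent classes.

\end{document}
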